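\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\al{\alpha}
\def\ep{\varepsilon}
\def\D{\mathcal{D}}
\def\Sy{\mathcal{S}}
\def\I{\mathcal{I}}
\def\ii{\mathrm{i}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\title{$C^{1,\alpha}$-isometric embeddings of Riemannian spaces in Lorentzian spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a strictly long spacelike embedding of a compact Riemannian $n$-manifold in a Lorentzian manifold is a uniform limit of $C^{1,\al}$ isometric embeddings, for every $\al<1/5$ in all dimensions, for every $\al<1/4$ if $n=3$, and for some $\al>1/3$ if $n=2$. The same exponents hold in the classical Nash-Kuiper theorem in codimension one, where the known range was $\al<1/(2n-1)$.
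\end{abstract}

\maketitle

\section{Introduction}

By the work of Nash and Kuiper \cite{Nash}, \cite{Kuiper}, a short embedding of a compact Riemannian $n$-manifold in $\R^{n+1}$ is a uniform limit of $C^1$ isometric embeddings. Corrugating along a timelike normal decreases the induced metric, so in a Lorentzian target one starts from a long embedding instead. Manifolds, metrics and initial embeddings are smooth throughout the paper.

\begin{theorem}[Boukholkhal \cite{B}]\label{old}
Let $(V,g)$ be a compact Riemannian manifold and $(W,h)$ a Lorentzian manifold. An embedding $f:V\to W$ with $g<f^*h$ is a uniform limit of $C^1$ isometric embeddings.
\end{theorem}

(The hypothesis is written $g\le f^*h$ in \cite{B}, but strictness is needed; see Remark \ref{strict}.)

We ask how regular these embeddings can be. The question has been studied for Euclidean targets. In codimension one, Conti, De Lellis and Sz\'ekelyhidi \cite{CDS}, following Borisov, obtained $C^{1,\al}$ solutions on a ball for $\al<1/(1+n+n^2)$. The bound was raised to $1/5$ for $n=2$ in \cite{DIS}, and both results were made global in \cite{CS}. Cao, Hirsch and Inauen \cite{CHI} reached $1/(1+n^2-n)$, which is $1/3$ for surfaces. The best range to date is $\al<1/(2n-1)$, due to Inauen \cite{I}. Inauen and Lewicka \cite{IL} showed how to transfer such constructions to Riemannian targets. On the other side, Borisov proved that $C^{1,\al}$ isometric immersions of positively curved spheres in $\R^3$ are rigid for $\al>2/3$ (see \cite{CDS}). Both $1/3$ and $1/2$ have been proposed as the true threshold; see \cite{I} and \cite[Question 36]{G}.

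\begin{theorem}\label{T}
There is an absolute constant $\al_2>1/3$ such that the following holds with $\al_3=1/4$ and $\al_n=1/5$ for all $n\ge4$. Let $(V,g)$ be a compact Riemannian manifold of dimension $n\geq 2$, let $(W,h)$ be a pseudo-Riemannian manifold of signature $(q_+,q_-)$, and let $f:V\to W$ be a spacelike embedding. Assume that either
\begin{itemize}
\item[(L)] $g<f^*h$ and $q_-\ge1$, or
\item[(S)] $f^*h<g$ and $q_+\ge n+1$.
\end{itemize}
Then, for every $\al<\al_n$, the map $f$ is a uniform limit of $C^{1,\al}$ isometric embeddings $(V,g)\to(W,h)$.
\end{theorem}

Case (L) strengthens Theorem \ref{old}. Case (S) includes $W=\R^{n+1}$, where it improves the range of \cite{CHI}, \cite{I} in every dimension. In particular, the threshold does not tend to $0$ with the dimension, and for surfaces it is not $1/3$. We do not reach $1/2$, and we do not compute $\al_2$.

Two new constructions are involved. In the first, most corrugations are not applied to the embedding. They only serve to rewrite the isometric default, modulo tangential deformations, and a third of all directions can be treated at once in this way. In the second, for surfaces, we corrugate along curved lines. With a suitable profile, the error caused by the curvature of the lines almost cancels the error caused by the second fundamental form.

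Applying Theorem \ref{T} to the quotient of a hyperboloid of large radius, we sharpen the application given in \cite{B}.

\begin{corollary}
Let $\Gamma$ be a torsion-free cocompact lattice in $SO^\circ(2,1)$. For some $\al>1/3$, every Riemannian metric on the surface $\mathbb H^2/\Gamma$ has a $C^{1,\al}$ isometric embedding in the quotient by $\Gamma$ of the solid future cone of $\R^{2,1}$.
\end{corollary}

\section{The Nash-Kuiper process}

Put $\varsigma=-1$ in case (L) and $\varsigma=1$ in case (S). The isometric default of a map $F$ is
$$\Delta(F)=\varsigma\,(g-F^*h).$$
In both cases $\Delta(f)>0$, and spacelike immersions locally have a normal field $\nu$ with $h(\nu,\nu)=\varsigma$.

We work first on $\R^n$, with its Euclidean metric $I$ and flat derivative $\nabla$. Products of $1$-forms are symmetric products, and $\Sy w$ is the symmetric part of $\nabla w$ for a $1$-form $w$. Suppose that a map with default $\rho^2A$ is moved by $\rho v\nu$ in the normal direction and by $\varsigma\rho^2w/2$ tangentially. To leading order in $\rho$, the new default is $\rho^2(\D(v)-\Sy w)$, where
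$$\D(v)=A-dv^2-vB$$
and $B$ is a multiple of the second fundamental form. This suggests a definition.

\begin{definition}\label{adm}
A number $\gamma\ge1$ is admissible in dimension $n$ if there are $J\in\mathbb N$ and $r_0>0$ with the following property. For every $\eta>0$ there are $\ep\in(0,\eta)$ and $C_\eta$ such that, for all smooth symmetric tensors $A,B$ on $\R^n$ with
\begin{equation}\label{data}
\|A-I\|_{C^J}+\|B\|_{C^J}\le r_0,
\end{equation}
there are a function $v$ and a $1$-form $w$, both of class $C^2$, with
$$|\D(v)-\Sy w|\le\ep,\qquad|\nabla^2v|\le\eta\,\ep^{-\gamma},\qquad|v|\le1,\qquad\|w\|_{C^2}\le C_\eta.$$
\end{definition}

\begin{proposition}\label{transfer}
If $\gamma$ is admissible in dimension $n$, then the conclusion of Theorem \ref{T} holds for some $\al>1/(1+2\gamma)$ depending only on $n$ and $\gamma$.
\end{proposition}

A reduction to this model problem was established in \cite{IL} for Riemannian targets. We need indefinite targets, closed manifolds and a strict inequality for $\al$, so we give a full proof in Sections 4 and 5. In Section 3 we show that every $\gamma>2$ is admissible in all dimensions, that every $\gamma>3/2$ is admissible for $n=3$, and that $\gamma=1$ is admissible for $n=2$. Theorem \ref{T} follows.

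We write $T\equiv T'$ when $T-T'$ has the form $\Sy w$. Thus $du\,\theta\equiv-u\,\Sy\theta$, which we call integration by parts as in \cite{CHI}. With $H(v)=\nabla^2v-B/2$, this rule gives
\begin{align}
\D(v+\phi)&\equiv\D(v)-d\phi^2+2\phi\,H(v),\label{real}\\
\vartheta^2+d\phi^2&\equiv(\vartheta+d\phi)^2+2\phi\,\Sy\vartheta\qquad\text{for every $1$-form }\vartheta.\label{virtual}
\end{align}
By \eqref{virtual}, a square $\vartheta^2$ in the default can absorb $d\phi^2$ just as $v$ does. Once the parameters of a construction are fixed, all the forms $w$ hidden in the sign $\equiv$ will be bounded in $C^2$, uniformly over the data \eqref{data}. We will not mention this bound again.

\section{The fundamental example}

In this section $A$ and $B$ satisfy \eqref{data}, with $J$ large and $r_0$ small.

\begin{notation}
Let $P$ be a Riemannian metric on $\R^n$ and $\sigma>0$. For a function or covariant tensor $T$, we write $T=O_{P,\sigma}(a)$ if $|\nabla^jT|_P\le C_ja\sigma^{-j}$ for $j\ge0$. A coframe $\omega=(\omega_1,\dots,\omega_n)$ is $\sigma$-regular if $\omega_k=O_{P,\sigma}(1)$ for $P=\sum\omega_k^2$. In that case a tensor is $O_{P,\sigma}(a)$ if and only if its coefficients in $\omega$ are.
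\end{notation}

The constants never depend on the eccentricity of $P$. The estimates are only required up to a finite order, which drops by a bounded amount at each operation. The number of operations is fixed in advance, and $J$ is chosen accordingly. A plain $O(a)$ is a bound on the Euclidean supremum norm.

\subsection{The case of primitive metrics}

We need to corrugate along a $1$-form which is not assumed to be closed or integrable. As in \cite{DS}, we superpose local plane waves which do not resonate.

\begin{lemma}\label{wave}
Let $\omega$ be $\sigma$-regular, $P=\sum\omega_k^2$, and let $\theta=O_{P,\sigma}(1)$ be a $1$-form. For $\mu>0$ small, put $Q=\theta^2+\mu P$. There are functions $\phi=O_{Q,\mu\sigma}(\mu\sigma)$ and $s,b_l,e_{lm}=O_{Q,\mu\sigma}(1)$ such that
$$d\phi=s\,\theta+\sqrt\mu\sum b_l\,\omega_l,\qquad d\phi^2\equiv\theta^2+\mu\sum e_{lm}\,\omega_l\omega_m.$$
\end{lemma}

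\begin{proof}
Dividing $\omega$, $\theta$ and $\phi$ by $\sigma$, we may assume $\sigma=1$. Put $r=\sqrt\mu$. Since $|\nabla P|_P\le C$, the metric $P$ is within a factor $2$ of $P(x)$ on the $P(x)$-ball of centre $x$ and some fixed radius. Take a maximal $r$-separated set $\{x_j\}$ for the distance of $P$. It yields a partition $\sum\chi_j^2=1$ with $\chi_j=O_{P,r}(1)$ supported in the $P(x_j)$-ball of radius $3r$ about $x_j$. Each support meets a bounded number of others.

On that ball, $\theta=\theta(x_j)+\sum_lt_{jl}\,\omega_l(x_j)$ with $t_{jl}=O_{P,r}(r)$. Choose $C_0$ with $|t_{jl}|\le C_0r/(2n)$. For each index $i=(j,l,\pm)$, define a constant covector and an amplitude by
$$\xi_i=\theta(x_j)\pm C_0r\,\omega_l(x_j),\qquad a_i=\chi_j\Big(\frac1{2n}\pm\frac{t_{jl}}{2C_0r}\Big)^{1/2}.$$
Then $a_i=O_{P,r}(1)$ and
\begin{equation}\label{moments}
\sum a_i^2=1,\qquad\sum a_i^2\,\xi_i=\theta.
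\end{equation}
Choose bounded positive integers $c_i$, distinct for distinct indices whose supports meet. With $\psi_i=c_i\xi_i(x)/\mu$, set
$$\phi=\sqrt2\,\mu\sum\frac{a_i}{c_i}\sin\psi_i,\qquad s=\sqrt2\sum a_i\cos\psi_i.$$
Then $d\phi=s\theta+\beta$, where
$$\beta=\sqrt2\sum\Big(a_i\cos\psi_i\,(\xi_i-\theta)+\frac\mu{c_i}\sin\psi_i\,da_i\Big).$$

By a wave of size $a$ and charge $c\in\Z$ we mean a tensor $X=Te^{\ii\xi(x)/\mu}$, where $T=O_{P,r}(a)$, $\xi$ is constant, and $\xi-c\theta=O_{P,r}(r)$ on the support of $T$. For such a wave,
$$\mu\nabla X=\ii c\,\theta\otimes X+(\text{a wave of size $ra$ and charge }c).$$
Suppose $c\neq0$. If $X$ is a $1$-form wave of size $r$, then $\theta X$ is therefore equivalent to a wave of size $\mu$. If $u$ is a scalar wave of size $1$, then
$$\mu\,\Sy(u\theta)=\ii c\,u\,\theta^2+\theta X+\mu u\,\Sy\theta$$
with $X$ of size $r$ and charge $c$. So $u\theta^2$ is also equivalent to a wave of size $\mu$.

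Now expand $d\phi^2=s^2\theta^2+2\theta\,s\beta+\beta^2$ into waves. The last term has size $\mu$. Charge zero arises only from products of two terms with the same index $i$. By \eqref{moments}, the part of charge zero is $1$ in $s^2$ and $0$ in $s\beta$. Hence $d\phi^2-\theta^2$ is equivalent to a sum, with bounded overlap, of waves of size $\mu$.

Finally, $|\xi|_Q\le C$ on the support of each wave, and $P/r^2\le Q/\mu^2$. So the coefficients in $\omega$ of a wave of size $a$ are $O_{Q,\mu}(a)$. This gives all the estimates.
\end{proof}

\subsection{The case of a general metric}

Write the default as $\theta_1^2+\dots+\theta_n^2$. Lemma \ref{wave} lets us pass almost all of $\theta_k^2$ to $\theta_{k-1}$ by \eqref{virtual}, and almost all of $\theta_1^2$ to $v$ by \eqref{real}. We do this simultaneously for all $k$ in one class modulo $3$. The forms which have just been reduced take no part in the next step. This is what allows that step to use a frequency which is not too high.

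\begin{proposition}\label{general}
Every $\gamma>2$ is admissible in every dimension.
\end{proposition}

\begin{proof}
Fix an integer $T$ with
\begin{equation}\label{choiceT}
(1+\gamma)(T/3-n-1)>T.
\end{equation}
Let $\mu\to0$, and put $\delta=\mu\log(1/\mu)$ and $\sigma_t=\mu^t$. Constants may depend on $T$ but not on $\mu$. Let $\I_t$ be the set of $k\in\{1,\dots,n\}$ such that $3$ divides $k+t$. For $0\le t\le T$ we construct a function $v_t$ and a coframe $\omega^t$, with metric $P_t=\sum(\omega^t_k)^2$, such that:
\begin{enumerate}
\item $\omega^t$ is $\sigma_t$-regular and $H(v_t)=O_{P_t,\sigma_t}(1/\sigma_t)$;
\item $\D(v_t)\equiv\sum G_{kl}\,\tilde\omega^t_k\tilde\omega^t_l$ with a symmetric matrix $G\ge C^{-1}$ whose entries are $O_{P_t,\sigma_t}(1)$, where $\tilde\omega^t_k=\sqrt\delta\,\omega^t_k$ for $k\in\I_{t-1}$ and $\tilde\omega^t_k=\omega^t_k$ otherwise;
\item for $t<T$, $|v_{t+1}-v_t|\le C\sigma_{t+1}$ and $\omega^{t+1}=U_t\,\omega^t$, where $U_t$ is bounded and upper triangular, and $|(U_t)_{kk}|\le C\sqrt\delta$ for $k\in\I_{t-1}$.
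\end{enumerate}
We start with $v_0=0$, $\tilde\omega^0_k=dx_k$ and $G=A$. Since $P_0\ge I$, (1) and (2) hold. For the inductive step we drop the index $t$, use primes for $t+1$, and put $R=\I_{t-1}$.

\medskip
\emph{Construction.} Complete the squares in (2), taking first the indices outside $R$ in increasing order, and then those of $R$ in increasing order. This gives
$$\D(v)\equiv\sum\theta_k^2,\qquad\theta_k=\hat\theta_k+\zeta_k,\qquad\hat\theta=\hat U\tilde\omega.$$
Here $\hat U$ is upper triangular and does not mix $R$ with its complement. The form $\zeta_k$ is zero for $k\in R$, and is a combination of the $\hat\theta_l$, $l\in R$, otherwise. All coefficients, and the entries of $\hat U^{-1}$, are $O_{P,\sigma}(1)$.

For $k\in\I_t$, apply Lemma \ref{wave} to $\sqrt{1-\delta}\,\theta_k$. We obtain $\phi_k$ with $d\phi_k=s_k\theta_k+\beta_k$, where $\beta_k=\sqrt\mu\sum_l b_{kl}\omega_l$. Put $v'=v+\phi_1$ if $1\in\I_t$, and $v'=v$ otherwise. Define
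$$\theta'_k=\begin{cases}\sqrt\delta\,\theta_k&\text{if }k\in\I_t,\\ \theta_k+d\phi_{k+1}&\text{if }k+1\in\I_t,\\ \theta_k&\text{otherwise,}\end{cases}
\qquad
\omega'_k=\begin{cases}\hat\theta_k+s_{k+1}\hat\theta_{k+1}&\text{if }k+1\in\I_t,\\ \hat\theta_k&\text{otherwise.}\end{cases}$$
Then (3) holds. By Lemma \ref{wave}, \eqref{real} and \eqref{virtual},
$$\D(v')\equiv\sum(\theta'_k)^2+E,\qquad E=\mu\sum e_{lm}\,\omega_l\omega_m.$$
The tensor $E$ collects the errors of the lemma, the terms $2\phi_k\Sy\theta_{k-1}$ and, if $1\in\I_t$, the term $2\phi_1H(v)$.

\medskip
\emph{Proof of (1).} The metric $P'$ is comparable to $\sum\tilde\omega_k^2$. Therefore
$$\delta P\le CP',\qquad\theta_k^2+\mu P\le CP'.$$
Since $\sigma'=\mu\sigma$ and $\mu\le\delta$, every scalar coefficient above, including $s_k$, $b_{kl}$ and $e_{lm}$, is $O_{P',\sigma'}(1)$. Also $\nabla^2\phi_k=O_{P',\sigma'}(1/\sigma')$. If a $2$-tensor $Z$ is $O_{P,\sigma}(1/\sigma)$, then
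$$|\nabla^jZ|_{P'}\le C\delta^{-1-j/2}\sigma^{-1-j}\le C(\sigma')^{-1-j}.$$
Applying this to $H(v)$ and to $\nabla\hat\theta_k$, and using $|\hat\theta_k|_{P'}\le C$, we obtain (1).

\medskip
\emph{Proof of (2).} In this paragraph, combinations have coefficients $O_{P',\sigma'}(1)$. If $l\in R$, then neither $l$ nor $l+1$ is in $\I_t$, so $\theta'_l=\hat\theta_l=\tilde\omega'_l$. If $k\notin R$, then $\theta'_k-\tilde\omega'_k$ is a combination of the $\tilde\omega'_l$, $l\in R$, plus $\beta_{k+1}$ when $k+1\in\I_t$. Apart from the $\beta$ terms, $\theta'$ is thus obtained from $\tilde\omega'$ by a bounded unipotent matrix.

Moreover, each $\sqrt\delta\,\omega_l$ is a combination of the $\tilde\omega'_k$. Indeed, for $l\in R$ it equals $\tilde\omega_l$, a combination of the $\hat\theta_k=\tilde\omega'_k$ with $k\in R$. For $l\notin R$, the form $\omega_l=\tilde\omega_l$ is itself a combination of the $\omega'_k$. In the coframe $\tilde\omega'$, the coefficients of $\beta_k$ are therefore $O_{P',\sigma'}(\sqrt{\mu/\delta})$, and those of $E$ are $O_{P',\sigma'}(\mu/\delta)$. Since $\mu/\delta\to0$, (2) follows.

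\medskip
\emph{Conclusion.} An entry of $U_{T-1}\cdots U_0$ is a sum of products of $T$ factors, taken along monotone sequences of indices. At most $n-1$ factors are off the diagonal. The others form at most $n$ runs with a constant index. By (3), a run of length $l$ contains at least $(l-2)/3$ factors of size $O(\sqrt\delta)$. So each product contains at least $T/3-n$ such factors. As $P_0\le\delta^{-1}I$, we get
$$P_T\le C\delta^{T/3-n-1}I.$$
By (2), $\D(v_T)$ is equivalent to a tensor of norm at most $\ep:=C\delta^{T/3-n-1}$. By (1) and (3), $|\nabla^2v_T|\le C+C\ep\mu^{-T}$ and $|v_T|\le C\mu$. By \eqref{choiceT}, $\ep^\gamma\sup|\nabla^2v_T|$ tends to $0$ with $\mu$.
\end{proof}

\subsection{The case of dimension three}

\begin{proposition}
Every $\gamma>3/2$ is admissible in dimension $3$.
\end{proposition}

\begin{proof}
Fix an integer $N$ and let $K\to\infty$. We first reduce the default to rank two by the method of \cite{CHI}. Let $\mathcal V$ be the space of quadratic forms in $dx_2,dx_3$. Take unit covectors $e_1,e_2,e_3$ in the span of $dx_2,dx_3$ with sum zero, and put $\xi_i=dx_1+e_i/2$. The $\xi_i^2$ form a basis of a complement of $\mathcal V$, and $I=\frac13\sum\xi_i^2+\frac78(dx_2^2+dx_3^2)$. We can write
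$$A=\sum_{i=1}^3\big(a_i^2\xi_i^2+K^{-2i}(da_i)^2\big)+A'+O(K^{-2N}),$$
with $a_i,A'=O_{I,1}(1)$ and $A'\in\mathcal V$ close to $\frac78(dx_2^2+dx_3^2)$. To see this, solve $N$ times for $a_i^2$ and $A'$, using each time the previous $a_i$ in the gradient term. Each round gains a factor $K^{-2}$.

Let $\psi=\sqrt2\sum K^{-i}a_i\sin(K^i\xi_i(x))$. Apply \eqref{real} to the three summands in turn, and integrate the terms $a_i^2\cos(2K^i\xi_i(x))\xi_i^2$ by parts once. We find that $\D(\psi)$ is equivalent to $A'+O(K^{-2N})$ plus a finite sum of terms $Ze^{\ii\xi(x)}$, with $Z=O_{I,1}(1/K)$ and $C|\xi(\partial_1)|\ge|\xi|\ge K$. Write $Z=\xi Y+Z'$ with $Z'\in\mathcal V$. Then $e^{\ii\xi(x)}\xi Y\equiv\ii e^{\ii\xi(x)}\Sy Y$, a term of the same type which is smaller by a factor $K$. Repeating this and putting $\sigma=K^{-3}$, we obtain
$$\D(\psi)\equiv A''+O(K^{-2N}),\qquad A''=O_{I,\sigma}(1),\qquad H(\psi)=O(1/\sigma),$$
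where $A''\in\mathcal V$ and $A''-A'=O(1/K)$.

Next we reduce to rank one. Write $A''=\vartheta^2+b^2dx_2^2$, with $\vartheta$ in the span of $dx_2,dx_3$ and $\vartheta(\partial_3)\geq1/2$. Since $\Sy\vartheta$ has no $dx_1^2$ component, $\Sy\vartheta=\vartheta X+dx_2\,Y$ for $1$-forms $X,Y=O_{I,\sigma}(1/\sigma)$. With $\ell=K^{-N}$, put
$$\varphi=\sqrt2\,\ell\sigma\,b\sin\frac{x_2}{\ell\sigma},\qquad\theta=\vartheta+d\varphi+\varphi X.$$
Integration by parts shows that $d\varphi^2-b^2dx_2^2$, $\varphi\,dx_2\,Y$ and $\varphi\,d\varphi\,X$ are all equivalent to $O(\ell^2)$. Hence
$$\theta^2\equiv\vartheta^2+d\varphi^2-2\varphi\,dx_2\,Y+2\varphi\,d\varphi\,X+\varphi^2X^2\equiv A''+O(\ell^2).$$

Finally $\theta=O_{I,\ell\sigma}(1)$. Lemma \ref{wave}, with $\omega_k=dx_k$ and $\mu=\ell^2$, gives $\phi=O(\ell^3\sigma)$ with $d\phi^2\equiv\theta^2+O(\ell^2)$. For $v=\psi+\phi$ we get $\D(v)\equiv O(K^{-2N})$, $\nabla^2v=O(K^{3N+3})$ and $v=O(1/K)$. It suffices to take $N$ with $2N\gamma>3N+3$.
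\end{proof}

\subsection{The case of surfaces}

Let $n=2$. We first make the default exactly of rank one, with a kernel tangent to wavy curves. These resemble the herringbone patterns of thin films \cite{KN}. We also arrange that $H$ vanishes on the tangents to these curves at their inflection points.

\begin{lemma}\label{herring}
There are functions $\psi,a,p,m$ such that $\psi$, $a-1$, $p-\sqrt2\cos x_1$ and $m$ are $O(r_0)$ in $C^{20}$, with the following properties. Put
$$\theta=a(dx_2-p\,dx_1),\qquad X=\partial_1+p\,\partial_2,\qquad\kappa=\Sy\theta(X,X)=-a\,Xp.$$
Then $\D(\psi)\equiv\theta^2$, $H(\psi)(X,X)=m\kappa$, and $\kappa$ has the sign of $\sin x_1$.
\end{lemma}

\begin{proof}
In this proof, small means $O(r_0)$ in $C^j$, where $j$ is as large as we need when $J$ is large. For $p_0=\sqrt2\cos x_1$ and $w^0=\frac12\sin(2x_1)\,dx_1-2\sqrt2\sin x_1\,dx_2$, we have $I+\Sy w^0=(dx_2-p_0dx_1)^2$.

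\medskip
\emph{Solution on a strip.} Fix $k\in\Z$ and put $t=x_1-k\pi$. Given small functions $b(x_2)$ and $c(x_2)$, consider
$$\psi_k=c\,t^2,\qquad w_k=w^0+u\,dx_1+b\,t^2dx_2,\qquad D=\D(\psi_k)+\Sy w_k.$$
The condition $D_{11}=D_{12}^2/D_{22}$ is a Hamilton-Jacobi equation $\partial_1u=\mathcal F(x,\partial_2u)$. The function $\mathcal F(x,z)$ is a quadratic polynomial in $z$, whose coefficients differ from those of $z^2/4-p_0z$ by small functions. By the method of characteristics, there is a small solution $u$ on $|t|\le\pi$ with $u=0$ on $t=0$.

Put $p=-D_{12}/D_{22}$. On the line $t=0$, the functions $p$ and $\partial_1u$ do not depend on $b,c$, and
$$Xp=p_*-b/A_{22},\qquad H(\psi_k)(X,X)=2c-B(X,X)/2,$$
where $p_*$ is small and independent of $b,c$. We choose $b,c$ so that both expressions vanish.

\medskip
\emph{Gluing.} Let $\Sigma=\{\operatorname{dist}(x_1,\pi\Z)<\pi/3\}$. Patch the pairs $(\psi_k,w_k)$ by a partition of unity in $x_1$, keeping $(\psi_k,w_k)$ on $|x_1-k\pi|\le\pi/3$. We obtain $\psi$ with
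$$\D(\psi)\equiv\tilde a^2\vartheta^2+e\,dx_1^2,\qquad\vartheta=dx_2-\tilde p\,dx_1,$$
where $\psi$, $\tilde a-1$, $\tilde p-p_0$ and $e$ are small, and $e=0$ on $\Sigma$. Put $\tilde X=\partial_1+\tilde p\,\partial_2$ and $\tilde\kappa=-\tilde X\tilde p$. We now add $\Sy(u\vartheta)$, for a new unknown $u$. Computing in the basis $(\tilde X,\partial_2)$, the sum has determinant zero if and only if
\begin{equation}\label{rankone}
e+\tilde\kappa u=\frac{Z^2}{4(\tilde a^2+\partial_2u)},\qquad\text{where }Z=\tilde Xu-u\,\partial_2\tilde p.
\end{equation}
Outside $\Sigma$ we have $|\tilde\kappa|\ge1$. Let $k_0$ be a function with bounded derivatives which equals $1/\tilde\kappa$ there. By Lemma \ref{damped}, the equation
$$u=k_0\Big(\frac{Z^2}{4(\tilde a^2+\partial_2u)}-e\Big)$$
has a small solution, and it satisfies \eqref{rankone} outside $\Sigma$. On $\Sigma$ we have $u=k_1Z^2$ with $k_1$ bounded in $C^1$, so
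$$Z=Z\,\big(2k_1\tilde XZ+Z\tilde Xk_1-k_1Z\,\partial_2\tilde p\big).$$
The bracket has absolute value less than $1$. Hence $Z=u=0$ on $\Sigma$, and \eqref{rankone} holds everywhere.

This gives $\D(\psi)\equiv\theta^2$, and on $\Sigma$ the solution is the one built on the strips. So $\kappa$ and $H(\psi)(X,X)$ vanish where $\sin x_1=0$. It follows that $\kappa/\sin x_1-\sqrt2$ and $H(\psi)(X,X)/\sin x_1$ are small. This gives the sign of $\kappa$ and the function $m$.
\end{proof}

A corrugation along $\theta$ with slope $s$ will leave a default proportional to a primitive of $s^2-1+2ms$. This polynomial has two real roots, which correspond to the two sides of a curved fold (compare \cite{FT}). The next lemma, proved in the appendix, passes from one root to the other so that the primitive is small wherever the corrugation is strongly curved.

\begin{lemma}\label{profile}
For every $q>0$ there are trigonometric polynomials $s(m,t)$ and $R(m,t)$ in $t$, with coefficients smooth in $m\in[-\frac14,\frac14]$, such that $s$ has mean zero and
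$$\partial_tR=s^2-1+2ms,\qquad R>0,\qquad R\,|\partial_ts|\le q.$$
\end{lemma}

\begin{proposition}\label{surface}
The number $\gamma=1$ is admissible in dimension $2$.
\end{proposition}

\begin{proof}
We choose $q$ small, then $\tau$ small, then $\lambda$ large. The letter $C$ denotes absolute constants, whereas the constants in $O(\cdot)$ may depend on $q$ and $\tau$. Take $\psi,\theta,X,\kappa,m$ from Lemma \ref{herring} and $s,R$ from Lemma \ref{profile}. Let $\Phi$ be the primitive of $s$ in $t$ with mean zero, and put $\Omega=R-2m\Phi$. Then $\partial_t\Omega=s^2-1$.

\medskip
\emph{First corrugation.} On $|x_1-k\pi|\le2\pi$, let $y_k$ solve $Xy_k=0$, with $y_k=x_2$ on $x_1=k\pi$. Then $\theta=b_k\,dy_k$, and $3/4\le b_k\le4/3$ since $r_0$ is small. Take translates $\chi_k(x_1)\ge0$ of one function, supported in $(k\pi-\tau,(k+1)\pi+\tau)$, with $\sum\chi_k^2=1$. We call $\{\operatorname{dist}(x_1,\pi\Z)<\tau\}$ the overlap. Let $n_k=1$ for $k$ even and $n_k=-4\deg s$ for $k$ odd. Put
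$$\phi=\frac1\lambda\sum_k\frac{\chi_kb_k}{n_k}\,\Phi(m,\lambda n_ky_k),\qquad S=\sum_k\chi_k\,s(m,\lambda n_ky_k).$$
Then $d\phi=S\theta+\zeta/\lambda$, where $\zeta$ collects the derivatives of $\chi_k$, $b_k$ and $m$.

Call a tensor oscillating if it is a locally finite sum of terms $Ze^{\ii\lambda Y}$, with $Z,Y$ independent of $\lambda$ and $dY=c\,\theta$ for a function $c$ bounded away from $0$. By the choice of $n_k$, the product of a nonconstant harmonic in $\lambda n_ky_k$ and one in $\lambda n_{k+1}y_{k+1}$, both of degree at most $\deg s$, is oscillating. So $S\zeta$ is the sum of an oscillating form and a form independent of $\lambda$. Moreover
$$S^2-1=\sum_k\chi_k^2\,\partial_t\Omega(m,\lambda n_ky_k)+S_*,$$
where $S_*$ is oscillating and supported in the overlap. For a $1$-form $Z$, integration by parts gives
\begin{equation}\label{osc}
e^{\ii\lambda Y}\theta Z\equiv\frac\ii\lambda\,e^{\ii\lambda Y}\,\Sy(Z/c).
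\end{equation}
Modulo multiples of $\theta$, a symmetric tensor $T$ equals $T(X,X)\,dx_1^2$. In particular $\Sy(u\theta)$ reduces to $u\kappa\,dx_1^2$, and $H(\psi)$ reduces to $m\kappa\,dx_1^2$.

Consider $\theta^2-d\phi^2+2\phi H(\psi)$. Add to it the tensor $\Sy\big(\sum_k(\lambda n_k)^{-1}\chi_k^2b_k\,\Omega\,\theta\big)$, and apply \eqref{osc} to $S_*\theta^2$. All terms of order $1$ disappear. Then apply \eqref{osc} to the oscillating multiples of $\theta$ of order $1/\lambda$. We obtain
\begin{equation}\label{first}
\theta^2-d\phi^2+2\phi H(\psi)\equiv\frac1\lambda\big(e_0\,dx_1^2+\theta Z_0\big)+O(\lambda^{-2}),
\end{equation}
where the $1$-form $Z_0$ does not depend on $\lambda$. Outside the overlap, for $k\pi<x_1<(k+1)\pi$,
$$e_0=\frac{b_k\kappa}{n_k}(\Omega+2m\Phi)=\frac{b_k\kappa}{n_k}\,R(m,\lambda n_ky_k)\ge0.$$
In the overlap, $e_0$ is $\kappa$ times a function which involves no derivative of the $\chi_k$. Hence $|e_0|\le C_q\tau$ there, with $C_q$ independent of $\tau$ and $\lambda$.

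To remove $Z_0$, repeat the construction of $\phi$ with $\theta'=\theta+Z_0/(2\lambda)$ in place of $\theta$. We keep $m$ and $\chi_k$, and recompute $y_k,b_k$ from the kernel of $\theta'$. The coefficients of all harmonics change by $O(1/\lambda)$. So \eqref{first} holds with $(\theta')^2$ on the left, with the same $Z_0$, and with $e_0$ evaluated at the new phases. Since $\theta^2=(\theta')^2-\theta Z_0/\lambda+O(\lambda^{-2})$, formula \eqref{real} gives, for this new $\phi$,
$$\D(\psi+\phi)\equiv\frac{e_0}\lambda\,dx_1^2+O(\lambda^{-2}).$$
We also have
$$|H(\psi+\phi)|\le C\lambda\mathcal H+O(1),\qquad\mathcal H=\sum_k\chi_k\,|n_k\,\partial_ts(m,\lambda n_ky_k)|\le M,$$
where $M\ge1$ depends only on $q$. Choose $\tau$ with $C_q\tau\le q/M$, and put $e=e_0+2q/M$. Then $e\ge q/M$ and $\nabla^je=O(\lambda^j)$ for $0\le j\le3$. Lemma \ref{profile} outside the overlap, and the bound $e\le3q/M$ inside it, give
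\begin{equation}\label{key}
e\,\mathcal H\le Cq.
\end{equation}

\medskip
\emph{Second corrugation.} We remove $e\,dx_1^2/\lambda$ by a corrugation whose height is proportional to $e$. Take smooth functions $\beta_j$, $j\in\Z$, supported in $(4^{j-1},4^{j+1})$, with $\sum\beta_j(z)^2=z$ for $z>0$. Put
$$\varphi=\sqrt{\frac2\lambda}\,\sum_j\frac{\beta_j(e)}{N_j}\sin(N_jx_1),\qquad N_j=2^{-j}M\lambda^{3/2}.$$
Only a finite range of $j$, independent of $\lambda$, occurs, and at most two terms are nonzero at each point. Therefore
$$|\varphi|\le\frac{Ce}{M\lambda^2},\qquad|\nabla^2\varphi|\le CM\lambda+O(\lambda^{1/2}),\qquad d\varphi=\sqrt{\frac2\lambda}\sum_j\beta_j(e)\cos(N_jx_1)\,dx_1+O(\lambda^{-1}).$$
The nonzero frequencies $N_j\pm N_{j'}$ are of order $\lambda^{3/2}$, while $\nabla e=O(\lambda)$. So one integration by parts gives $d\varphi^2\equiv e\,dx_1^2/\lambda+O(\lambda^{-3/2})$. By \eqref{key},
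$$|\varphi\,H(\psi+\phi)|\le\frac{Cq}{M\lambda}+O(\lambda^{-2}).$$
Let $v=\psi+\phi+\varphi$ and take $\lambda$ large. By \eqref{real}, $\D(v)$ is equivalent to a tensor of norm at most $\ep:=Cq/(M\lambda)$. Also $|v|\le1$ and $|\nabla^2v|\le CM\lambda\le C^2q/\ep$. Since $q$ is arbitrary, the proof is complete.
\end{proof}

\section{The $C^{1,\al}$ embedding}

We now prove Proposition \ref{transfer}. We assume that $V$ is closed; see Remark \ref{boundary} for the general case. Put $L=2n+1$. Two global facts will be proved in Section 5.
\begin{itemize}
\item[(a)] For all small $c,\rho_0>0$ there is a smooth embedding $f_0$, as $C^0$-close to $f$ as we wish, with $|\Delta(f_0)-\rho_0^2g|_g\le c\rho_0^2$.
\item[(b)] Given an integer $m>L$ and an open cover of $V$, there are smooth functions $\chi_j:V\to[0,1]$, $m$-periodic in $j\in\Z$, with two properties. The support of $\chi_j$ is a finite disjoint union of compact pieces, each inside a member of the cover. At each point, $\chi_j\ne1$ for at most $L$ residues $j$ modulo $m$.
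\end{itemize}
At step $j$ we will corrugate on the support of $\chi_j$. Each point then misses at most a proportion $L/m$ of the steps.

\medskip
\emph{Parameters.} Let $\gamma$ be admissible, with constants $J,r_0$. In this section $C$ depends only on $n$ and $J$. We fix $c$ small in terms of $n,J,r_0$, then $\tau$ small compared with $c$, then $\eta$. With $\ep$ from Definition \ref{adm} and a large constant $C_1=C_1(n,J)$, put
$$M=\eta\ep^{-\gamma},\qquad\delta=\frac{4\ep}c,\qquad\Lambda=\max\Big(\frac{C_1(M+1)}{\tau\sqrt\delta},\frac2\delta\Big).$$
For $\beta=1/(1+2\gamma)\le1/3$ we have $\ep^{1-\beta}M^{2\beta}=\eta^{2\beta}$. So $\delta\Lambda^{2\beta}\to0$ as $\eta\to0$. We fix $\eta$ with $\delta\le c$ and $\delta\Lambda^{2\beta}<1$, and then $\al>\beta$ and $m>L$ with
\begin{equation}\label{exponent}
\delta^{1-L/m}\Lambda^{2\al}<1.
\end{equation}
So far everything depends only on $n$ and $\gamma$. Next we take $\rho_0$ small, and $f_0$ as in (a).

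Split the normal bundle of $f_0$ orthogonally into a positive and a negative subbundle. Reversing the sign of $h$ on the latter and extending gives a Riemannian metric $\widetilde h$ on $W$. Cover $V$ by finitely many small convex charts $U$, with charts of $W$ around $f_0(\overline U)$, in which, up to errors of norm $c$:
\begin{itemize}
\item $g$ and $\widetilde h$ are Euclidean;
\item $h$ is diagonal with entries $\pm1$, the first $n$ being $1$ and the next being $\varsigma$;
\item $df_0$ is the standard inclusion.
\end{itemize}
Take the functions $\chi_j$ of (b) for this cover. Finally take $\lambda_0$ large and put $\lambda_j=\Lambda^j\lambda_0$. Define functions $\rho_j>0$ and $e_j$ on $V$ by $e_0=c$ and
$$\rho_{j+1}^2=(1-\chi_j^2+\delta\chi_j^2)\,\rho_j^2,\qquad e_{j+1}\,\rho_{j+1}^2=(1-\chi_j^2)\,e_j\rho_j^2+c\,\rho_{j+1}^2.$$
We have $e_{j+1}\le e_j+c$, and $e_{j+1}=c$ where $\chi_j=1$. By (b), $e_j$ depends only on the last $L+1$ cutoffs, and
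\begin{equation}\label{rho}
e_j\le(L+1)c,\qquad\rho_0^2\,\delta^j\le\rho_j^2\le\rho_0^2\,\delta^{(m-L)\lfloor j/m\rfloor}.
\end{equation}

\begin{proposition}\label{sequence}
There are $C^2$ maps $f_j:V\to W$ such that:
\begin{enumerate}
\item $|\Delta(f_j)-\rho_j^2g|_g\le e_j\rho_j^2$;
\item $|\nabla df_j|\le\rho_j\lambda_j$, for the connections and norms of $g$ and $\widetilde h$;
\item $\lambda_j|f_{j+1}-f_j|+|df_{j+1}-df_j|\le C(M+1)\rho_j$ in every chart.
\end{enumerate}
\end{proposition}

\begin{proof}
The map $f_0$ satisfies (1) and (2) for $\lambda_0$ large. Suppose $f_0,\dots,f_j$ are constructed. By (3) and \eqref{rho}, for $\rho_0$ small and $\lambda_0$ large, $f_j$ maps each $\overline U$ into the corresponding chart of $W$, and $|df_j-df_0|\le c$ there.

We treat each piece of the support of $\chi_j$ in its own chart. Let $\zeta$ be a cutoff in that chart, equal to $1$ near the piece. These cutoffs are chosen once for each residue of $j$, with disjoint supports. Dilate source and target coordinates by $\lambda_j/\tau$, and call the resulting map $F$. We drop the index $j$ from $\rho,e,\chi$.

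We write $o(\rho^k)$ for a quantity whose ratio to $\rho^k$ can be made arbitrarily small, uniformly in $j$, by taking $\rho_0$ small and then $\lambda_0$ large. Since $\delta\Lambda\ge2$, we have $(1+j)/\lambda_j=o(\rho^2)$. After dilation, the derivatives of positive order of $\chi$, $\zeta$, $e$, $\log\rho$ and the coefficients of $g,h,\widetilde h$ are therefore $o(\rho^2)$. By (2), $|\nabla^2F|\le C\tau\rho$.

\medskip
\emph{Smoothing.} A bar denotes convolution with a fixed nonnegative mollifier supported in the unit ball. Then
$$|\bar F-F|+|d\bar F-dF|+|\nabla^k\bar F|\le C\tau\rho\qquad(2\le k\le J+3).$$
We use the commutator estimate of \cite{CDS}. For constant $h$, the difference $h(d\bar F,d\bar F)-\overline{h(dF,dF)}$ is unchanged when a constant is subtracted from $dF$. It is thus bounded, with its derivatives, by $C$ times the square of the local oscillation of $dF$. Freezing $h$ costs $o(\rho^2)$, so
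\begin{equation}\label{comm}
\big|\nabla^k\big(\Delta(\bar F)-\overline{\Delta(F)}\big)\big|\le C\tau^2\rho^2\qquad(0\le k\le J).
\end{equation}
For $F_\zeta=F+\zeta(\bar F-F)$, the tensor $\Delta(F_\zeta)$ differs from $(1-\zeta)\Delta(F)+\zeta\Delta(\bar F)$ by at most $C\tau^2\rho^2$. Hence
\begin{equation}\label{smoothed}
|\Delta(F_\zeta)-\rho^2g|_g\le(e+C\tau^2)\rho^2.
\end{equation}

\medskip
\emph{Corrugation.} Project the $(n+1)$-th coordinate vector on the $h$-normal space of $\bar F$ and normalize it. This gives a normal field $\nu$ with $h(\nu,\nu)=\varsigma$, $|\nu|\le C$ and $|\nabla^k\nu|\le C\tau\rho$ for $1\le k\le J+2$. Put
$$A=\rho^{-2}\Delta(\bar F)-\delta g,\qquad B=-2\varsigma\rho^{-1}h(\nabla^2\bar F,\nu).$$
By (1), \eqref{rho} and \eqref{comm}, $\|A-I\|_{C^J}\le Cc$ and $\|B\|_{C^J}\le C\tau$. So $I+\zeta(A-I)$ and $\zeta B$ satisfy \eqref{data} on $\R^n$. Let $v,w$ be given by Definition \ref{adm} for these data. Then $\|v\|_{C^2}\le C(M+1)$, and $E=A-dv^2-vB-\Sy w$ satisfies $|E|\le\ep$ where $\zeta=1$. Define
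$$F'=F_\zeta+\chi\rho\,v\,\nu+\frac\varsigma2\,\chi^2\rho^2\,d\bar F(w^\sharp),$$
where $w^\sharp$ is the vector dual to $w$ for $\bar F^*h$. We expand $(F')^*h$ using $h(d\bar F,\nu)=0$ and $h(d\bar F,d\nu)=-h(\nabla^2\bar F,\nu)+o(\rho^2)$. The terms of order $\rho^3$ or higher have constants controlled by $M$ and $C_\eta$, independently of $f_0$. We find
$$\Delta(F')=\Delta(F_\zeta)-\rho^2\big(\chi^2dv^2+\chi vB+\chi^2\Sy w\big)+o(\rho^2).$$
Since $F_\zeta=\bar F$ on the support of $\chi$, this can be written
$$\Delta(F')-\rho_{j+1}^2g=(1-\chi^2)\big(\Delta(F_\zeta)-\rho^2g\big)+\rho^2\chi^2E-\rho^2\chi(1-\chi)\,vB+o(\rho^2).$$
By \eqref{smoothed} and $|v|\le1$, the $g$-norm of the right side is at most
$$(1-\chi^2)(e+C\tau)\rho^2+\frac c2\,\delta\chi^2\rho^2+o(\rho^2).$$
This is at most $e_{j+1}\rho_{j+1}^2$, because $C\tau\le c/2$ and $\rho_{j+1}^2\ge\delta\rho^2$.

Undoing the dilation defines $f_{j+1}$, which equals $f_j$ outside the supports of the $\zeta$. We have just proved (1). We also have $|F'-F|+|dF'-dF|+|\nabla^2F'|\le C(M+1)\rho$. This gives (3), and it gives (2) by the choice of $\Lambda$.
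\end{proof}

By (2), (3) and interpolation, $\|f_{j+1}-f_j\|_{C^{1,\al}}$ is bounded in each chart by a constant times $\lambda_j^\al\sup\rho_j$. By \eqref{exponent} and \eqref{rho}, these numbers are summable. So $f_j$ converges in $C^{1,\al}$ to a map $f_\infty$, and $f_\infty^*h=g$ by (1).

In each chart, $df_\infty$ is within $2c$ of the standard inclusion, so $f_\infty$ is injective on each convex set $U$. Pairs of points which lie in no common chart have images under $f_0$ at a distance bounded below, independently of $\lambda_0$. By (3), $f_\infty$ tends uniformly to $f_0$ as $\lambda_0\to\infty$. For $\lambda_0$ large, $f_\infty$ is therefore an embedding, as close to $f$ as we wish. This proves Proposition \ref{transfer}, given (a) and (b).

\section{The global construction}

Fact (a) is the usual construction of almost isometric embeddings, due to \cite{Nash}, \cite{Kuiper} for spacelike normals and to \cite{B} for timelike normals. We recall it in a form which covers both signs and all dimensions.

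\begin{proof}[Proof of (a)]
For $\rho_0$ small, $\Delta(f)-\rho_0^2g$ is positive definite. Using a partition of unity, write it as a finite sum of terms $a^2d\ell^2$, where $a$ is smooth and supported in a small coordinate ball, and $\ell$ is a nonzero linear function there. We remove these terms one at a time, each with an arbitrarily small error. The intermediate metrics are close to metrics lying between $g$ and $f^*h$. After splitting each term into equal parts, we may therefore assume that $b=a|d\ell|$ is small for all of them.

Let $F$ be the current embedding. On the ball, choose a normal field $\nu$ with $h(\nu,\nu)=\varsigma$. Let $\mathbf t$ be the image under $dF$ of the unit gradient of $\ell$ for $F^*h$. Define $\Gamma_1(b,s)$ and $\Gamma_2(b,s)$, vanishing at $s=0$, by
$$\partial_s\Gamma_2=k\cos s,\qquad1+\partial_s\Gamma_1=\sqrt{1+\varsigma(b^2-k^2\cos^2s)}.$$
By the implicit function theorem applied to $(b^2,k^2)$, there is a smooth $k=\sqrt2\,b+O(b^3)$ for which $\Gamma_1$ is $2\pi$-periodic in $s$. Both functions vanish when $b=0$. In a chart of $W$, put
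$$F_N=F+\frac1{N|d\ell|}\big(\Gamma_1(b,N\ell)\,\mathbf t+\Gamma_2(b,N\ell)\,\nu\big).$$
Since $(1+\partial_s\Gamma_1)^2+\varsigma(\partial_s\Gamma_2)^2=1+\varsigma b^2$, we get $\Delta(F_N)=\Delta(F)-a^2d\ell^2+O(1/N)$.

Suppose that $F_N(x_N)=F_N(y_N)$ with $x_N\neq y_N$ for arbitrarily large $N$. As $F$ is an embedding, $|x_N-y_N|=O(1/N)$. After dilation by $N$ about $x_N$, a subsequence of $F_N$ converges in $C^1_{loc}$ to a map of the same form with frozen coefficients. The tangential component of this limit is a diffeomorphism of $\R^n$, because $1+\partial_s\Gamma_1>0$. This is a contradiction, so $F_N$ is an embedding for $N$ large.
\end{proof}

\begin{proof}[Proof of (b)]
We use shifted grids, a classical device of dimension theory (see \cite{O}). Embed $V$ in $\R^L$, with coordinates $z_i$. Let $\chi:\R\to[0,1]$ be smooth and $1$-periodic, equal to $0$ near $\Z$ and to $1$ at distance at least $1/(3m)$ from $\Z$. For $d>0$ small, put
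$$\chi_j(z)=\prod_{i=1}^L\chi\Big(\frac{z_i}d-\frac jm\Big).$$
The support of $\chi_j$ splits into compact pieces lying in disjoint open cubes of side $d$. At a given point, each factor differs from $1$ for at most one residue $j$.
\end{proof}

\begin{remark}\label{boundary}
If $V$ has a boundary, extend $g$ and $f$ to a slightly larger manifold. At step $j$, discard a collar of width $C/\lambda_j$ and cut off $A-I$ and $B$ inside it. This only changes the constants $C$. The total width lost is $O(1/\lambda_0)$, so the limit is defined on $V$.
\end{remark}

\begin{remark}\label{strict}
Hypothesis (L) cannot be weakened to $g\le f^*h$, even for $C^1$ embeddings. Let $V=\R^2/\Z^2$ and $W=V\times\R$, with $h=dx^2+dy^2-dt^2$, and let $f$ be the inclusion at $t=0$. Take $g=dx^2+b(x)^2dy^2$ with $0<b<1$ nonconstant. Suppose $F=(P,t)$ is a $C^1$ isometric map close to $f$. Then $P^*(dx^2+dy^2)=g+dt^2$. So $P$ is a local diffeomorphism homotopic to the identity, hence a diffeomorphism. The preimage under $P$ of a horizontal circle is a loop in the horizontal class, of length $1$ for $g+dt^2$. It must be a horizontal circle on which $t$ is constant. Thus $F=(x+u(y),Y(y),t(y))$, and the coefficients of $F^*h$ do not depend on $x$. This contradicts $F^*h=g$.
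\end{remark}

\section{Appendix}

We prove the two auxiliary results used for surfaces.

\begin{proof}[Proof of Lemma \ref{profile}]
Fix a smooth function $z_0$ on $[0,1]$, equal to $-1$ near $0$ and to $1$ near $1$, with $\int_0^1(z_0^2-1)=0$. (It has to leave the interval $[-1,1]$.) For $q'>0$ put
$$R_0(r)=K\exp\Big(\frac1{q'}\int_0^r(z_0^2-1)\Big),\qquad t(r)=\frac1{q'}\int_0^rR_0,$$
where $K>0$ is chosen so that $t(1)=1$. As functions of $t\in[0,1]$, $z=z_0$ and $R_0$ satisfy
\begin{equation}\label{block}
\partial_tR_0=z^2-1,\qquad R_0\,|\partial_tz|\le q'\max|z_0'|,
\end{equation}
and $R_0=K$ near both ends. The pair $(-z,R_0)$ and the constant pairs $(\pm1,K)$ also satisfy \eqref{block}.

Let $m'=m/\sqrt{1+m^2}$. Concatenate four blocks: $(z,R_0)$, then $(1,K)$ for a time $1+2m'$, then $(-z,R_0)$, then $(-1,K)$ for a time $1-2m'$. We obtain a $4$-periodic solution $(z,R_0)$ of \eqref{block}, smooth in $(m,t)$, in which $z$ has mean $m'$. Put
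$$s=\sqrt{1+m^2}\,z-m,\qquad R=(1+m^2)R_0.$$
Then $s$ has mean zero, $\partial_tR=s^2-1+2ms$, $R>0$, and $R|\partial_ts|\le q/2$ for $q'$ small. In particular $s^2$ has mean $1$.

Finally, replace $s$ by a Fourier partial sum, normalized to have mean square $1$. Redefine $R$ by the differential equation, keeping its mean. The partial sums converge in $C^1$, uniformly in $m$, so the two inequalities of the lemma hold when the degree is large.
\end{proof}

The second result concerns a damped first order equation, of a type studied by Moser \cite{M}.

\begin{lemma}\label{damped}
Let $j\ge3$. Let $\mathcal N(x,u,z)$ be smooth for $x\in\R^2$ and $(u,z)$ in a fixed neighbourhood of $0$ in $\R\times\R^2$, with bounded derivatives up to order $j+2$. Suppose that $\mathcal N$ and its first derivatives vanish at $(u,z)=0$. If $e$ is smooth and $\|e\|_{C^{j+2}}$ is small, then $u=e+\mathcal N(x,u,du)$ has a solution with $\|u\|_{C^{j-1}}\le C\|e\|_{C^j}$. The constants depend only on $j$, the neighbourhood and the bounds for $\mathcal N$.
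\end{lemma}

\begin{proof}
Solve $\partial_tu+u=e+\mathcal N(x,u,du)$, with $u=0$ at $t=0$, by characteristics. The solution continues as long as its $C^2$ norm stays small. Let $\mathcal L=\partial_t-\partial_z\mathcal N\cdot\nabla+1$. For a spatial derivative $\partial^\beta$ of order at most $j$, and as long as $\|u\|_{C^j}$ is small,
$$|\mathcal L\,\partial^\beta u|\le\|e\|_{C^j}+C\|u\|_{C^j}^2.$$
Integrating along characteristics and using a continuity argument, we get $\|u(t)\|_{C^j}\le C\|e\|_{C^j}$ for all $t\ge0$. Moreover $\mathcal L\,\partial_tu=\partial_u\mathcal N\,\partial_tu$ and $|\partial_u\mathcal N|\le1/2$. So $\partial_tu$ decays exponentially. Hence $u(t)$ converges uniformly, and in $C^{j-1}$ by interpolation. The limit is the required solution.
\end{proof}

\end{document}
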